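\documentclass[reqno,a4paper]{amsart}

\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Automatic continuity for groups of $C^1$-diffeomorphisms]{Automatic continuity for the group of $C^1$-diffeomorphisms of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
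Let $M$ be a closed smooth manifold. We prove that every homomorphism from the group of $C^1$-diffeomorphisms of $M$ to a separable topological group is continuous.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a closed smooth manifold, and let $\Diff^r(M)$ be its group of $C^r$-diffeomorphisms, endowed with the $C^r$-topology. We are interested in how much of this topology is encoded in the group law. A topological group is said to have the \emph{automatic continuity property} if every homomorphism from it to a separable topological group is continuous. The property fails for $\R$, because of Hamel bases, and for $\mathrm{SL}_2(\mathbb{C})$, because of the wild automorphisms of $\mathbb{C}$. We refer to \cite{RosendalSuarez} for a survey.

Rosendal and Solecki \cite{RosendalSolecki} established automatic continuity for the homeomorphism groups of the line and the circle. Rosendal \cite{Rosendal} extended this to compact surfaces, and Mann \cite{MannAC} to all compact manifolds. For diffeomorphism groups, the results in the literature restrict the target or the homomorphism. Filipkiewicz \cite{Filipkiewicz} showed that isomorphisms between diffeomorphism groups are induced by diffeomorphisms, and Kallman \cite{Kallman} that these groups have a unique Polish group topology. Mann \cite{MannHom} classified homomorphisms between groups of sufficiently regular diffeomorphisms of one-manifolds. Hurtado \cite{Hurtado} proved that all homomorphisms $\Diff_0^\infty(M)\to\Diff_0^\infty(N)$ between identity components are continuous, for closed manifolds $M$ and $N$. Chen and Mann \cite{ChenMann} pointed out that in finite regularity the problem was open even for actions on manifolds, and they therefore assume continuity in their structure theorems.

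In this paper, we settle the problem in class $C^1$, in every dimension and for every target.

\begin{thm}\label{thm:main}
Let $M$ be a closed smooth manifold. Then every homomorphism from $\Diff^1(M)$ to a separable topological group is continuous.
\end{thm}

The same holds for the identity component $\Diff_0^1(M)$ (see Section~\ref{sec:end}). Thus every action of these groups by isometries of a separable metric space, or by homeomorphisms of a compact metric space or of a manifold, is continuous. Moreover, the $C^1$-topology is the finest separable group topology on $\Diff^1(M)$. Some assumption on the boundary is needed, since on $\Diff^1_+([0,1])$ one may compose $f\mapsto\log f'(0)$ with a discontinuous endomorphism of $\R$.

The proofs for homeomorphism groups find small sets on which the homomorphism is under control, and then compress large sets into these by homeomorphisms close to the identity. No $C^1$-small diffeomorphism performs such a compression. We replace it by a procedure which makes a discontinuity more and more periodic. Its key ingredient is that a translation by $\eps l$ can be cut off at scale $l$ at a $C^1$-cost of order $\eps$, however small $l$ is. This is false in higher regularity, and our argument does not decide the case of $\Diff^r(M)$ with $r>1$.

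\subsection{Outline of the proof}
The question is local, so let $\varphi$ be a homomorphism defined on the compactly supported diffeomorphisms of a box. We measure its discontinuity by a number $\omega(\varphi)$, the \emph{defect}. If a diffeomorphism $a$ moves a set $O'$ off itself, then $D_a(f)=f\cdot afa^{-1}$ is a homomorphism on the diffeomorphisms supported in $O'$. We call $\varphi\circ D_a$ a doubling of $\varphi$, and prove two statements.
\begin{enumerate}
\item Along any infinite sequence of doublings in which the images of the elements $a$ tend to the identity, the defect becomes arbitrarily small (Proposition~\ref{prop:chain}).
\item Every $\varphi$ of positive defect has a doubling which almost preserves the defect, and for which $\varphi(a)$ is close to the identity (Proposition~\ref{prop:double}).
\end{enumerate}
Together, they force $\omega(\varphi)=0$.

The first statement is a diagonal argument. Applied to translations, it shows that $\varphi$ has small defect on diffeomorphisms which repeat the same pattern on a large number $Q$ of disjoint sheets. In Section~\ref{sec:cutting} we deduce that sparse periodic sets carry little defect, and that translating along a fine periodic set changes little the size of a discontinuity.

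For the second statement, we start from an arbitrary discontinuity. We store its $Q$ pieces in two patterns repeated on all sheets, in such a way that each sheet can recover its own piece by a word of length four, whatever the value of $Q$. The recovered pieces come back slightly translated. Hence the discontinuity is almost entirely carried by the errors, which are patched together from a fixed number of elements with arbitrarily small image. For a discontinuity of this special form, a telescoping identity produces the element $a$.

\section{Preliminaries}\label{sec:prelim}

\noindent In this section, we define the defect and prove the two criteria that we will use to bound it. Fix $d\ge1$. For an open set $U\subset\R^d$, let $G(U)$ be the group of $C^1$-diffeomorphisms of $\R^d$ with compact support in $U$. For a compact set $K$, let $G_K$ be the Polish group of those supported in $K$. Put $\nu(f)=\sup\|Df-I\|$. A $C^1$ map which is the identity outside a compact set and has $\nu(f)<1$ is a diffeomorphism, and $f_m\to\id$ in $G_K$ if and only if $\nu(f_m)\to0$. A \emph{null sequence in $U$} is a sequence converging to the identity in $G_K$ for some compact $K\subset U$.

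A \emph{region} is a set $J\times Y\subset\R\times\R^{d-1}$, where $J$ is a finite union of bounded open intervals with disjoint closures, and $Y$ is a bounded open box (a point if $d=1$). We write $f^g=gfg^{-1}$ and $[f,g]=fgf^{-1}g^{-1}$. The following identity, valid in any group, will be used three times:
\begin{equation}\label{eq:telescope}
\text{if}\quad \xi=u\,u^{b}\,u^{b^2}\cdots u^{b^{L-1}},\quad\text{then}\quad u\,\xi^b=\xi\,u^{b^L}.
\end{equation}

\subsection{The defect of a homomorphism}
Until Section~\ref{sec:end}, $H$ is a Polish group with a bounded, compatible, left-invariant metric $\dist$. Given a homomorphism $\varphi$ with values in $H$, we write $|f|=|f|_\varphi=\dist(\varphi(f),1)$. Then $|f^{-1}|=|f|$ and $|fg|\le|f|+|g|$. If $\varphi$ is defined on $G(O)$ and $U\subset O$ is open, we set
\[
\omega(\varphi;U)=\sup\Big\{\limsup_m|f_m| : (f_m)\text{ is a null sequence in }U\Big\}.
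\]
The \emph{defect} of $\varphi$ is $\omega(\varphi)=\omega(\varphi;O)$.

\begin{lemma}\label{lem:dense}
Let $\varphi\colon G\to H$ be a homomorphism from a Polish group, and let $\eta>0$. Every $f\in G$ sufficiently close to the identity has the following properties:
\begin{enumerate}
\item $f$ is a limit of elements $e_m$ with $|e_m|<\eta$;
\item there is a sequence $t_m\to1$ in $G$ such that $\varphi(t_m)$ converges in $H$ and $\lim|t_m|\ge|f|-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure of the graph of $\varphi$ in $G\times H$ is a Polish group which projects onto $G$. A continuous surjective homomorphism between Polish groups is open \cite[Theorem~1.2.6]{BeckerKechris}. Hence, for $f$ near the identity, there are $e_m\to f$ with $\varphi(e_m)\to h$ and $\dist(h,1)<\eta$. This gives (1), and $t_m=fe_m^{-1}$ gives (2).
\end{proof}

In particular, if $(R_v)_{v\in\R}$ is a flow in the domain of $\varphi$, then $|R_\delta|\to0$ along some sequence of positive times $\delta\to0$.

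\subsection{Local perfectness}
The next lemma comes from splitting a diffeomorphism into smaller factors and repeating these on shrinking balls, a technique due to Tsuboi \cite{Tsuboi}. Since we need all the entries of the commutators to be small, we give the proof.

\begin{lemma}\label{lem:perfect}
Let $B$ be a region and $K\subset B$ a compact set. There is a compact set $K'\subset B$ such that, for every neighbourhood $V$ of the identity in $G_{K'}$, every $f\in G_K$ sufficiently close to the identity is a product of four commutators of elements of $V$.
\end{lemma}

\begin{proof}
The components of $B$ can be treated simultaneously, and each is diffeomorphic to $\R^d$. We may thus replace $B$ by $\R^d$ and $K$ by a closed ball. Choose a larger closed ball $E\supset K$ and two contracting homotheties $c_1,c_2$, centred in $E$, such that $K$, $c_1E$, $c_2E$ are pairwise disjoint. On $E$, each $c_i$ is the time-one map of a compactly supported smooth flow. Let $K'$ contain $E$ and the supports of these flows.

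For $f\in G_K$ with $\nu(f)\le1/2$, put $f_2=(\id+f)/2$ and $f_1=ff_2^{-1}$. If $Df(p)=I+A$, then
\[
Df_1(f_2(p))=(I+A)(I+A/2)^{-1}=I+(A/2)(I+A/2)^{-1}.
\]
Thus $f_i\in G_K$ and $\nu(f_i)\le\frac23\nu(f)$. Iterating, we obtain elements $f_w$, indexed by the finite words in $\{1,2\}$, with $f_\emptyset=f$ and $f_w=f_{w1}f_{w2}$. Define homotheties by $C_\emptyset=\id$ and $C_{wi}=c_iC_w$. The balls $C_wK$ are pairwise disjoint, and conjugation by a homothety preserves $\nu$. Therefore
\[
g=\prod_w f_w^{C_w},\qquad g_1=\prod_w f_{w1}^{C_w},\qquad g_2=\prod_w f_{w2}^{C_w}
\]
converge in $G_E$, and $\nu(g_i)\le\nu(f)$. By construction, $g=g_1g_2$ and $g=f\,g_1^{c_1}g_2^{c_2}$.

We may assume that $V$ is open. Choose $L$ so that the time-$1/L$ maps $b_1,b_2$ of the two flows belong to $V$. Let $\xi_i$ be given by \eqref{eq:telescope} with $u=g_i$ and $b=b_i$. Then $g_i^{c_i}=g_i\kappa_i$, where $\kappa_i=[g_i^{-1},\xi_i^{-1}][\xi_i^{-1},b_i]$. Hence
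\[
f^{-1}=g_1\kappa_1g_2\kappa_2g_2^{-1}g_1^{-1}=\kappa_1^{g_1}\kappa_2^{g_1g_2}.
\]
As $f\to\id$, the elements $g_i$ and $\xi_i$ tend to the identity, so the entries of these four commutators eventually lie in $V$.
\end{proof}

\subsection{Two criteria for small defect}
The first criterion says that it is enough to control some extension of each diffeomorphism. It is a variant of the commutator trick of Rosendal \cite{Rosendal} and Mann \cite{MannAC}.

\begin{lemma}\label{lem:restriction}
Let $\varphi\colon G(O)\to H$ be a homomorphism, let $B\subset O$ be a region, and let $\eta>0$. Suppose that for every null sequence $(f_m)$ in $B$ there are $z_m\in G(O)$ with $\limsup|z_m|\le\eta$ and $z_m=f_m$ on $B$ for all large $m$. Then $\omega(\varphi;B)\le44\eta$.
\end{lemma}

\begin{proof}
If $z=f$ on $B$, then $[f,g]=[z,g]$ for all $g\in G(B)$. Hence
\begin{equation}\label{eq:comm}
\limsup|[f_m,g_m]|\le2\eta+2\limsup|g_m|
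\end{equation}
for every null sequence $(f_m)$ in $B$ and arbitrary $g_m\in G(B)$.

Let $K\subset B$ be compact, and let $K'$ be given by Lemma~\ref{lem:perfect}. Choose a smooth flow with compact support in $B$ whose time-one map moves $K'$ off itself. By Lemma~\ref{lem:dense}, this flow contains an element $b$ such that $|b|<\eta$ and $b^LK'\cap K'=\emptyset$ for some $L\ge1$.

Let $f_m,g_m\to\id$ in $G_{K'}$, and define $\xi_m$ by \eqref{eq:telescope} with $u=g_m^{-1}$. Then $(\xi_m)$ is a null sequence in $B$, and $[b,\xi_m]=g_mg_m'$, where $g_m'$ is supported in $\xi_mb^LK'$. By \eqref{eq:comm}, we have $\limsup|g_mg_m'|\le4\eta$. For large $m$ the support of $g'_m$ misses $K'$, so that $[f_m,g_m]=[f_m,g_mg_m']$. Using \eqref{eq:comm} again, we get $\limsup|[f_m,g_m]|\le10\eta$. Consequently $|[f,g]|\le11\eta$ for all $f,g$ in some neighbourhood of the identity in $G_{K'}$, and Lemma~\ref{lem:perfect} finishes the proof.
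\end{proof}

A \emph{doubling} of a region $O$ is a pair $(O',a)$, where $O'$ is a nonempty region with $\overline{O'}\subset O$, and $a\in G(O)$ satisfies $a\overline{O'}\cap\overline{O'}=\emptyset$. It gives a continuous homomorphism
\[
D_a\colon G_{\overline{O'}}\to G_{\overline{O'}\cup a\overline{O'}}\subset G(O),\qquad D_a(f)=f\,f^a.
\]
If $\varphi$ is defined on $G(O)$, we regard $\varphi\circ D_a$ as a homomorphism on $G(O')$. The second criterion is proved by running the diagonal argument of \cite{RosendalSolecki,Rosendal} on infinite products of the kind used by Anosov and Katok \cite{AnosovKatok}.

\begin{proposition}\label{prop:chain}
Let $O_0$ be a region and $\varphi_0\colon G(O_0)\to H$ a homomorphism. For $n\ge1$, let $(O_n,a_n)$ be a doubling of $O_{n-1}$, and put $\varphi_n=\varphi_{n-1}\circ D_{a_n}$. If $|a_n|_{\varphi_{n-1}}\to0$, then $\liminf\omega(\varphi_n)=0$.
\end{proposition}

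\begin{proof}
Fix $\eta>0$. Discarding any sufficiently large number of initial terms, we may assume that $|a_n|_{\varphi_{n-1}}<\eta$ for all $n$. It suffices to find $n$ with $\omega(\varphi_n)\le530\eta$.

Write $D_n=D_{a_n}$ and $G_n=G_{\overline{O_n}}$ for $n\ge1$, and put $G_0=G_{\overline{O_1}\cup a_1\overline{O_1}}$. Fix a complete metric on each $G_n$, and a dense sequence $(h_n)_{n\ge1}$ in $H$. Given elements $f_n\in G_n$, put $r_{n,n}=\id$ and
\[
r_{n,m}=f_{n+1}\cdot D_{n+1}(f_{n+2})\cdots (D_{n+1}\circ\cdots\circ D_{m-1})(f_m)\in G_n\qquad(0\le n<m).
\]
Once $f_1,\dots,f_{m-1}$ are chosen, there is a neighbourhood $V_m$ of the identity in $G_m$ such that, for $f_m\in V_m$, each $r_{n,m}$ is within $2^{-m}$ of $r_{n,m-1}$. Call $f\in V_m$ \emph{realizable} if there is $r\in G_m$ with
\begin{equation}\label{eq:realizable}
\dist\big(\varphi_0(r_{0,m-1})\,\varphi_{m-1}(fD_m(r)),\,h_m\big)<\eta.
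\end{equation}
Suppose that at every step we could choose an $f_m\in V_m$ which is not realizable. The limits $r_n=\lim_m r_{n,m}$ exist, and satisfy
\[
r_0=r_{0,m-1}\cdot(D_1\circ\cdots\circ D_{m-1})(f_mD_m(r_m))\qquad(m\ge1).
\]
Then $\varphi_0(r_0)$ is at distance at least $\eta$ from every $h_m$, which is absurd. So at some step $n$, every $f\in V_n$ is realizable.

From now on, lengths refer to $\varphi_{n-1}$, and $a=a_n$. Let $r$ satisfy \eqref{eq:realizable} for the identity, and let $r'$ satisfy it for a given $f\in V_n$. By left invariance, the element
\[
w=D_n(r)^{-1}fD_n(r')=(r^{-1}fr')\,(r^{-1}r')^a
\]
has $|w|<2\eta$. Since $a\overline{O_n}$ and $a^{-1}\overline{O_n}$ both miss $\overline{O_n}$, the element $z=w\,a^{-1}w^{-1}a$ agrees on $\overline{O_n}$ with $(r^{-1}fr')(r^{-1}r')^{-1}=r^{-1}fr$. Moreover, $|z|<6\eta$. As $r$ does not depend on $f$, the elements $r^{-1}fr$ fill a neighbourhood of the identity in $G_n$. Lemma~\ref{lem:restriction} gives $\omega(\varphi_{n-1};O_n)\le264\eta$. Finally, $|D_n(f)|\le2|f|+2\eta$, and hence $\omega(\varphi_n)\le530\eta$.
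\end{proof}

\section{Cutting and translating null sequences}\label{sec:cutting}

\noindent Fix a region $O=J\times Y$, a homomorphism $\varphi\colon G(O)\to H$, a compact box $Y_*\subset Y$, and an open box $Y'$ with $Y_*\subset Y'$ and $\overline{Y'}\subset Y$. We write points as $(x,y)\in\R\times\R^{d-1}$, and denote by $T_vf$ the conjugate of $f$ by the translation $(x,y)\mapsto(x+v,y)$. We now construct a group in which null sequences can be cut along hyperplanes $x=\text{const}$, and prove three estimates in it.

\subsection{The group $\cS$}
We first show that hyperplanes carry no defect.

\begin{lemma}\label{lem:thin}
For every $c\in J$ and $\eta>0$, there is an open interval $I$ with $c\in I\subset J$ and $\omega(\varphi;I\times Y')\le\eta$.
\end{lemma}

\begin{proof}
Put $\eta'=\eta/90$. Let $(R_v)$ be the flow of a smooth vector field with compact support in $O$, equal to $\partial_x$ on $[c-r,c+r]\times Y'$ for some $r>0$. Decreasing $r$, we may assume by Lemma~\ref{lem:dense} that $|R_v|<\eta'$ for a dense set of $v\in(0,r)$. Choose disjoint open intervals $I_n\subset(c,c+r)$, $n\ge1$, and a dense sequence $(h_n)$ in $H$. Put $B_n=I_n\times Y'$.

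There is an $n$ such that every $f\in G(B_n)$ with $\nu(f)<2^{-n}$ agrees on $B_n$ with some $z_f\in G(O)$ satisfying $\dist(\varphi(z_f),h_n)<\eta'$. Otherwise, choose a counterexample $f_n$ for each $n$. The product $\prod f_n$ belongs to $G(O)$, and its image is within $\eta'$ of some $h_n$, a contradiction.

For this $n$, the element $z_{\id}^{-1}z_f$ agrees with $f$ on $B_n$ and has length less than $2\eta'$. By Lemma~\ref{lem:restriction}, $\omega(\varphi;B_n)\le88\eta'$. Choose $v$ with $c+v\in I_n$ and $|R_v|<\eta'$. Conjugating by $R_v$ shows that $I=I_n-v$ works.
\end{proof}

An \emph{elementary set} is a locally finite union of intervals of $\R$. We identify elementary sets which differ by a locally finite set, and we take interiors, closures and boundaries for the representative which is the closure of its interior. We write $A\Subset J$ if $A$ is elementary and $\overline A$ is a compact subset of $J$.

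Consider null sequences in $\R^d$ whose terms are supported in $\R\times Y_*$. Two of them, $(s_m)$ and $(s'_m)$, \emph{agree over} an elementary set $A$ if there is a finite set $F$ such that, for every compact $C\subset\inte(A)\setminus F$, we have $s_m=s_m'$ on $C\times\R^{d-1}$ for all large $m$. Since null sequences converge uniformly to the identity, this relation is compatible with products and inverses. Let $\cS$ be the group of these sequences modulo agreement over $\R$.

For $s\in\cS$ and an elementary set $A$, there is a unique $s_A\in\cS$ which agrees with $s$ over $A$ and with $1$ over the complement $A^c$. To construct it, choose $w_m\to0$ with $\sup\|s_m-\id\|=o(w_m)$, and take
\[
\id+\kappa_m(x)(s_m-\id).
\]
Here $\kappa_m\colon\R\to[0,1]$ is smooth, is supported in $\inte(A)$, equals $1$ at distance at least $w_m$ from $A^c$, and satisfies $|\kappa_m'|\le4/w_m$. By uniqueness, $s\mapsto s_A$ is a homomorphism, and $\cS$ is the direct product of its images over the members of any finite elementary partition of $\R$. We say that $s$ is \emph{supported over $A$} if $s=s_A$. The translations $T_v$ act on $\cS$, and $T_v(s_A)=(T_vs)_{A+v}$.

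Let $\cS_J$ be the subgroup of elements supported over some $A\Subset J$. Such an element is represented by a null sequence $(s_m)$ in $O$, and we put
\[
\|s\|=\limsup|s_m|,\qquad \mu(A)=\sup\{\|s_A\|:s\in\cS\}\quad(A\Subset J).
\]
The number $\|s\|$ is well defined. Indeed, the quotient of two representatives is eventually supported in arbitrarily thin slabs around finitely many fixed hyperplanes, so its length tends to zero by Lemma~\ref{lem:thin}. The function $\|\cdot\|$ is symmetric and subadditive, and $\mu$ is monotone and subadditive. We will use the following facts.
\begin{enumerate}
\item[(a)] If $s,s'\in\cS_J$ agree over the complement of $A\Subset J$, then $\|s'\|\le\|s\|+\mu(A)$.
\item[(b)] Every finite subset of $J$ has neighbourhoods on which $\mu$ is arbitrarily small, by Lemma~\ref{lem:thin}. In particular, for $A\Subset J$ there are compact elementary sets $A'\subset\inte(A)$ with $\mu(A\setminus A')$ arbitrarily small.
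\item[(c)] For $A\Subset J$ we have $\mu(A)\le\omega(\varphi;\inte(A)\times Y')$, as follows from (b).
\end{enumerate}

Call $h\in G(O)$ \emph{horizontal} if $h(x,y)=(h_0(x),y)$ for all $y\in Y_*$, with $h_0$ independent of $y$. Such an $h$ acts on $\cS_J$ by conjugation, and $\|s^h\|\le\|s\|+2|h|$. If $h_0(x-\rho)=x$ for all $x\in A$, then $s^h$ agrees with $T_\rho s$ over $A$. A \emph{translation flow} on a compact set $K\subset J$ is the flow of a smooth vector field $\kappa(x)\gamma(y)\partial_x$ with compact support in $O$, where $\kappa=1$ near $K$ and $\gamma=1$ on $Y'$. Its elements are horizontal.

\subsection{Sheets}
We now apply Proposition~\ref{prop:chain} to doublings by translations.

\begin{lemma}\label{lem:sheets}
Let $E\Subset J$ be nonempty and $\eta>0$. There are an open elementary set $I$, a compact elementary set $I'\subset I$, and numbers $v_0,\dots,v_{Q-1}\in[0,\eta)$, with $Q\ge2$, such that the \emph{sheets} $I+v_j$ have disjoint closures contained in $\inte(E)$, and the following hold:
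\begin{enumerate}
\item $\mu\big(E\setminus\bigcup_j(I'+v_j)\big)\le\eta$.
\item Put $\Delta f=\prod_jT_{v_j}f$. The homomorphism $\varphi\circ\Delta$ on $G(I\times Y')$ has defect at most $\eta$, and $\|\Delta s\|\le\eta$ for every $s\in\cS$ supported over $I$.
\item There are $r>0$ and a dense set $\Theta\subset(-r,r)^Q$ as follows. The closed $3r$-neighbourhood $I''$ of $I'$ lies in $I$. For each $\theta\in\Theta$ there is a horizontal $g_\theta$, supported in $\bigcup_j(I+v_j)\times Y$, which satisfies $|g_\theta|<\eta$ and translates each $(I''+v_j)\times Y'$ by $\theta_j$ in the $x$-direction.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose open boxes $Y=Y_0\supset Y_1\supset\cdots\supset Y'$ with $\overline{Y_n}\subset Y_{n-1}$. Put $I_0=\inte(E)$ and $O_0=I_0\times Y_0$, and let $\varphi_0$ be the restriction of $\varphi$ to $G(O_0)$. We construct doublings $(O_n,a_n)$, with $O_n=I_n\times Y_n$, such that $a_n$ is the translation by some $\delta_n\in(0,2^{-n}\eta)$ on $\overline{O_n}$. Let $\Sigma_n$ be the set of subset sums of $\delta_1,\dots,\delta_n$. With the notation of Proposition~\ref{prop:chain}, we then have $\varphi_n(f)=\varphi(\prod_{v\in\Sigma_n}T_vf)$. We require that
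\[
|a_n|_{\varphi_{n-1}}<1/n,\qquad\mu\big((I_{n-1}+\Sigma_{n-1})\setminus(I_n+\Sigma_n)\big)<2^{-n-1}\eta.
\]
By (b), there is a nonempty compact elementary set $K\subset I_{n-1}$ such that $\mu((I_{n-1}\setminus K)+\Sigma_{n-1})<2^{-n-2}\eta$. Take a smooth vector field with compact support in $O_{n-1}$ which equals $\partial_x$ near $K\times\overline{Y_n}$. By Lemma~\ref{lem:dense}, its time-$\delta_n$ map $a_n$ satisfies the first requirement for some arbitrarily small $\delta_n>0$. Consider the intervals $(2k\delta_n,(2k+1)\delta_n)$, $k\in\Z$, for which $[2k\delta_n,(2k+2)\delta_n]$ meets $K$. Shrink each of them slightly, and let $I_n$ be their union. By (b), the second requirement holds if the shrinking is slight enough.

By Proposition~\ref{prop:chain}, $\omega(\varphi_n)\le\eta$ for some $n\ge1$. Take $I=I_n$ and $\{v_j\}=\Sigma_n$. This gives the first assertion of (2), and the second follows from it by (b). Item (1) holds for a sufficiently large $I'$, again by (b). For (3), choose $r$ and a smooth function $\kappa$, supported in $I$, with $\kappa=1$ on the $4r$-neighbourhood of $I'$. Let $\gamma$ be as in the definition of a translation flow, and let $g_\theta$ be the time-one map of $\sum_j\theta_j\kappa(x-v_j)\gamma(y)\partial_x$. Then $\theta\mapsto g_\theta$ is a homomorphism on $\R^Q$. Lemma~\ref{lem:dense} gives $\Theta$, after decreasing $r$.
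\end{proof}

\subsection{Sparse sets and partial translations}
In the next two lemmas, it is essential that the constants do not depend on the periodic set.

\begin{lemma}\label{lem:sparse}
Let $E\Subset J$ and $\eta>0$. There are $Q\in\N$ and $\eps>0$ with the following property. Let $B$ be an elementary set of period $P\le\eps$, and let $k\ge1$. Suppose that there are $q_0,\dots,q_{Q-1}\in\R$ such that no point lies in more than $k$ of the sets $\inte(B)+q_j$. Then $\mu(B\cap E)\le k\eta$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sheets} to $E$ and $\eta'=\eta/134$, and put $\eps=r$. Choose compact elementary sets $B_j\subset\inte(B)\cap(I'+v_j)$ with $\mu((B\cap E)\setminus\bigcup_jB_j)\le2\eta'$. Since $P\le r$, there is $\theta\in\Theta$ for which each $\theta_j-v_j$ is so close to $q_j$ modulo $P$ that
\[
C_j:=B_j+\theta_j-v_j\subset\inte(B)+q_j.
\]
The sets $C_j$ lie in $I$, and no point belongs to more than $k$ of them. Cut the line at their endpoints, and over each of the resulting intervals give distinct colours in $\{1,\dots,k\}$ to the sets $C_j$ which contain it. Translating back, we obtain a partition of $\bigcup_jB_j$ into $k$ elementary sets.

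Let $U$ be the interior of one of these sets, and let $(f_m)$ be a null sequence in $U\times Y'$. Write $f_m=\prod_jf_{m,j}$, with $f_{m,j}$ supported in $(I+v_j)\times Y'$. The sets $(U\cap(I+v_j))+\theta_j-v_j$ are pairwise disjoint. Hence $u_m=\prod_jT_{\theta_j-v_j}f_{m,j}$ is a null sequence in $I\times Y'$, and $z_m=g_\theta^{-1}(\Delta u_m)g_\theta$ agrees with $f_m$ on $U\times Y'$. Since $\limsup|z_m|\le3\eta'$, Lemma~\ref{lem:restriction} and (c) give $\mu(U)\le132\eta'$. Therefore $\mu(B\cap E)\le(132k+2)\eta'\le k\eta$.
\end{proof}

For $A\Subset J$ and $\rho\in\R$, the \emph{partial translation} $S_{A,\rho}\colon\cS_J\to\cS_J$ is defined by
\[
S_{A,\rho}\,s=(T_\rho s)_A\;s_{A^c}.
\]
The following lemma is where the scale invariance of the $C^1$-norm enters.

\begin{lemma}\label{lem:partial}
Let $E\Subset J$ and $\eta>0$. There is $\eps>0$ with the following property. Let $0<l\le P\le\eps$, let $A$ be an elementary set of period $P$ whose boundary points are at mutual distance at least $l$, and let $|\rho|\le\eps l$. Then
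\[
\|S_{A\cap E,\rho}\,s\|\le\|s\|+\eta\qquad\text{for every }s\in\cS_J.
\]
\end{lemma}

\begin{proof}
Put $\eta'=\eta/10$, and apply Lemma~\ref{lem:sheets} to $E$ and $\eta'$. Let $Q'$ and $\eps'$ be given by Lemma~\ref{lem:sparse} for $E$ and $\eta'$, and put $\lambda=1/(3Q')$. We take $\eps\le\min\{r,\eps',\lambda/4\}$, subject to one more condition below. Let $Z$ be the open $\lambda l$-neighbourhood of $\partial A$. The sets $Z+3j\lambda l$, $0\le j<Q'$, are pairwise disjoint, and so $\mu(Z\cap E)\le\eta'$.

Fix, independently of $A$, smooth functions $\kappa$ and $\gamma$ with values in $[0,1]$ and with compact supports in $I$ and $Y'$, equal to $1$ on $I''$ and $Y_*$ respectively. Let $\psi\colon\R\to[0,1]$ be smooth, of period $P$, equal to the indicator function of $A$ at distance at least $\lambda l/4$ from $\partial A$, and such that $|\psi'|\le4/(\lambda l)$. Put
\[
f(x,y)=\big(x+\rho\,\psi(x)\kappa(x)\gamma(y),\,y\big).
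\]
This map is supported in a fixed compact subset of $I\times Y'$, and $\nu(f)\le C\eps/\lambda$, where $C$ depends only on $\kappa$ and $\gamma$. By Lemma~\ref{lem:sheets}(2), we can choose $\eps$ so that $f$ is always a diffeomorphism with $|\Delta f|\le2\eta'$.

Choose $\theta\in\Theta$ such that each $v_j+\theta_j$ is within $\lambda l/4$ of $P\Z$, and put $h=(\Delta f)^{g_\theta}$. Then $h$ is horizontal, $|h|\le4\eta'$, and $h_0$ is the identity outside $E$. Within distance $r$ of $I'+v_j$, we have
\[
h_0(x)=x+\rho\,\psi(x-v_j-\theta_j).
\]
Let $x\in(I'+v_j)\setminus Z$. Since $|\rho|\le\min\{r,\lambda l/4\}$, we get $h_0(x-\rho)=x$ if $x\in A$, and $h_0(x)=x$ otherwise. Thus $s^h$ and $S_{A\cap E,\rho}\,s$ agree over the complement of $(Z\cap E)\cup(E\setminus\bigcup_j(I'+v_j))$. By (a), $\|S_{A\cap E,\rho}\,s\|\le\|s^h\|+2\eta'\le\|s\|+10\eta'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

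\noindent We now construct doublings which almost preserve the defect, and deduce the theorem. The starting point is the following proposition, stated in the setting of Section~\ref{sec:cutting}. It replaces a given discontinuity by a patchwork of very small elements, with the number of patches fixed in advance. We prove it in Section~\ref{sec:patch}.

\begin{proposition}\label{prop:patch}
Let $t\in\cS_J$ be represented by a null sequence $(t_m)$ in $O$ such that $\varphi(t_m)$ converges, and let $\eta>0$. There are $C\ge1$ and $E_1,\dots,E_C\Subset J$ with the following property. For every $\zeta>0$, there exist
\begin{enumerate}
\item a number $P\in(0,\zeta]$ and sets $A_c=I_c+P\Z$, where $I_c$ is an interval of length less than $P$, such that the sets $F_c=A_c\cap E_c$, $1\le c\le C$, are pairwise disjoint,
\item elements $\tau_1,\dots,\tau_C\in\cS_J$ with $\|\tau_c\|\le\zeta$,
\end{enumerate}
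such that $X=\prod_c(\tau_c)_{F_c}$ satisfies $\|X\|\ge\|t\|-\eta$.
\end{proposition}

\subsection{Doubling without losing the defect}

\begin{proposition}\label{prop:double}
Let $O$ be a region, let $\varphi\colon G(O)\to H$ be a homomorphism, and let $0<\eta_0<\omega(\varphi)$. There is a doubling $(O',a)$ of $O$ with $|a|_\varphi\le\eta_0$ and $\omega(\varphi\circ D_a)\ge\omega(\varphi)-\eta_0$.
\end{proposition}

\begin{proof}
Put $\omega=\omega(\varphi)$ and $\eta=\eta_0/18$. By Lemma~\ref{lem:dense}(2), there is a null sequence $(t_m)$ in $O=J\times Y$ such that $\varphi(t_m)$ converges and $\lim|t_m|\ge\omega-\eta$. Choose $Y_*$ so that its terms are supported in $\R\times Y_*$, and adopt the notation of Section~\ref{sec:cutting}.

We choose the constants in the following order. Let $C$ and $E_1,\dots,E_C$ be given by Proposition~\ref{prop:patch}. Let $\eps$ satisfy Lemma~\ref{lem:partial} for all the pairs $(E_c,\eta/C)$. Choose an integer $N\ge1/\eps$, and put $\zeta=\min\{\eps,\eta/(CN)\}$. Proposition~\ref{prop:patch} now gives $P$, $A_c$, $F_c$, $\tau_c$ and $X$, with $\|X\|\ge\omega-2\eta$. Let $(R_v)$ be a translation flow on a compact subset of $J$ which contains all the $E_c$, and over which all the $\tau_c$ are supported. Finally, let $\rho>0$ tend to zero along a sequence for which $|R_\rho|\to0$, and put $l=N\rho$. The symbol $o(1)$ refers to this last limit.

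We first construct a small element $\sigma$, which will correct the translation by $l$. Put
\[
\xi_c=\tau_c\,(T_\rho\tau_c)\cdots(T_{(N-1)\rho}\tau_c),\qquad\sigma_c=\tau_c^{-N}\xi_c,\qquad\sigma=\prod_c(\sigma_c)_{F_c}.
\]
Since $T_{i\rho}\tau_c$ is the conjugate of $\tau_c$ by $R_\rho^i$, we have $\|\xi_c\|\le N\zeta+o(1)$. Comparing the two sides over $F_c$ and over its complement, we see that
\[
(\sigma_c)_{F_c}=\tau_c^{-N}\,(S_{F_c,0}\,\tau_c)(S_{F_c,\rho}\,\tau_c)\cdots(S_{F_c,(N-1)\rho}\,\tau_c).
\]
Lemma~\ref{lem:partial}, with $E=F_c$ and $A=\R$, bounds the length of each of the last $N$ factors by $\zeta+o(1)$. Hence
\begin{equation}\label{eq:sigma}
\|\sigma\|\le2CN\zeta+o(1)\le2\eta+o(1).
\end{equation}
By \eqref{eq:telescope}, $T_l\tau_c=\xi_c^{-1}\tau_c\,(T_\rho\xi_c)$. Therefore
\begin{equation}\label{eq:key}
(T_l\tau_c)^{\sigma_c}=\tau_c\cdot\tau_c^{-N}(T_\rho\xi_c)\,\xi_c^{-1}\tau_c^N.
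\end{equation}
The gain is that a translation by $l$ has been traded for a translation by $\rho\le\eps l$, which can be cut off at scale $l$.

Next, we approximate $X$ by a doubled element. In each component $(p,q)$ of $A_c$, take the intervals $(p+2il,p+(2i+1)l)$ with $i\ge0$ and $p+(2i+2)l\le q$. Let $B_c$ be the union of all these intervals, and put
\[
W_c=B_c\cap E_c\cap(E_c-l),\qquad W=\bigcup_cW_c,\qquad X'=X_W\,(T_lX_W)^\sigma.
\]
The sets $W_c$ and $W_c+l$ are disjoint subsets of $F_c$. Let $Z$ be the $2l$-neighbourhood of the finite set $\bigcup_c\partial F_c$, so that $\mu(Z)=o(1)$. Outside $Z$, the sets $W_c$ and $W_c+l$ partition $F_c$, and $W_c+l$ coincides with $(B_c+l)\cap E_c$. Now $X'$ agrees with $\tau_c$ over $W_c$, and with $(T_l\tau_c)^{\sigma_c}$ over $W_c+l$. By \eqref{eq:key}, the element $X^{-1}X'$ agrees over the complement of $Z$ with
\[
\prod_c\tau_c^{-N}\big(S_{(B_c+l)\cap E_c,\rho}\,\xi_c\big)\,\xi_c^{-1}\tau_c^N.
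\]
The set $B_c+l$ has period $P\le\eps$, and its boundary points are at mutual distance at least $l$. By the choice of $\eps$, each factor of the product has length at most $2N\zeta+2\|\xi_c\|+\eta/C\le5\eta/C+o(1)$. Thus
\begin{equation}\label{eq:Xprime}
\|X'\|\ge\omega-7\eta-o(1).
\end{equation}

It remains to return from $\cS$ to diffeomorphisms. By \eqref{eq:sigma} and \eqref{eq:Xprime}, we can fix $\rho$ so that $\|\sigma\|<3\eta$, $\|X'\|>\omega-8\eta$, $|R_l|<\eta$, and $R_l$ is the translation by $l$ on $\overline W\times\overline{Y'}$. By (a) and (b), there is a compact elementary set $W'\subset\inte(W)$ such that $k=X_{W'}$ still satisfies
\[
\|k\,(T_lk)^\sigma\|>\omega-8\eta>0.
\]
Choose a region $O'=J'\times Y'$ with $W'\subset J'$ and $\overline{J'}\subset\inte(W)$. Represent $k$ by a null sequence $(k_m)$ in $G_K$, where $K=W'\times Y_*$, and $\sigma$ by a null sequence $(s_m)$ in $O$. Put $a_m=s_mR_l$.

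Since $R_l\overline{O'}$ misses $\overline{O'}$, the pair $(O',a_m)$ is a doubling with $|a_m|<4\eta$ for all large $m$. The sequence $D_{a_m}(k_m)$ represents $k\,(T_lk)^\sigma$. We can therefore fix $m$ so that, in addition, $|D_{a_m}(k_m)|>\omega-8\eta$, and so that Lemma~\ref{lem:dense}(1) gives a sequence $e_i\to k_m$ in $G_K$ with $|e_i|<\eta$. Put $a=a_m$. Then $(k_me_i^{-1})_i$ is a null sequence in $O'$, and
\[
|D_a(k_me_i^{-1})|\ge|D_a(k_m)|-2|e_i|-2|a|>\omega-18\eta.
\]
Hence $\omega(\varphi\circ D_a)\ge\omega-\eta_0$.
\end{proof}

\subsection{End of the proof}\label{sec:end}
We first claim that $\omega(\varphi)=0$ for every region $O$ and every homomorphism $\varphi\colon G(O)\to H$ to a Polish group. Suppose instead that $\omega=\omega(\varphi)>0$, and put $\varphi_0=\varphi$. Applying Proposition~\ref{prop:double} repeatedly, with $\eta_0=2^{-n-1}\omega$ at the $n$-th step, we obtain doublings $(O_n,a_n)$ and homomorphisms $\varphi_n=\varphi_{n-1}\circ D_{a_n}$ with
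\[
|a_n|_{\varphi_{n-1}}\to0\qquad\text{and}\qquad\omega(\varphi_n)\ge\omega/2\quad\text{for all }n.
\]
This contradicts Proposition~\ref{prop:chain}, and proves the claim.

Now let $M$ be a closed manifold of dimension $d\ge1$ (the case $d=0$ is trivial), and let $\varphi\colon\Diff^1(M)\to H$ be a homomorphism to a separable topological group. Dividing by the closure of the identity, we may assume that $H$ is Hausdorff. By a theorem of Guran \cite{Guran}, a separable Hausdorff group embeds as a topological subgroup in a product of second countable Hausdorff groups. Each of these embeds in its completion, which is Polish. So we may assume that $H$ is Polish.

Cover $M$ by charts $U_1,\dots,U_n$ whose images are boxes, and fix a subordinate smooth partition of unity $(\lambda_i)$ and a Riemannian metric. Let $f_m\to\id$ in $\Diff^1(M)$. For large $m$ we have $f_m(p)=\exp_p(V_m(p))$, where the vector fields $V_m$ tend to zero in the $C^1$-topology. The maps
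\[
f_{m,i}(p)=\exp_p\big((\lambda_1+\dots+\lambda_i)(p)\,V_m(p)\big),\qquad0\le i\le n,
\]
tend to the identity in the $C^1$-topology, and so are diffeomorphisms for large $m$. Then $f_m$ is the product of the $n$ elements $f_{m,i-1}^{-1}f_{m,i}$, the $i$-th of which forms a null sequence in $U_i$. By the claim, $\varphi(f_m)\to1$. This proves Theorem~\ref{thm:main}.\qed

\medskip

The statement for $\Diff^1_0(M)$ follows by induction of homomorphisms. Indeed, the set $\Lambda$ of its cosets in $\Diff^1(M)$ is countable. A homomorphism $\varphi\colon\Diff^1_0(M)\to H$ induces one from $\Diff^1(M)$ to the separable group $H^\Lambda\rtimes\Sym(\Lambda)$, and $\varphi$ is its coordinate at the trivial coset.

\section{Proof of Proposition~\ref{prop:patch}}\label{sec:patch}

\noindent We first isolate the algebraic identity behind the proof. It recovers any one of $Q$ elements of a group from four entries of two tables, and may be seen as a noncommutative analogue of the smooth locally decodable codes of Katz and Trevisan \cite{KatzTrevisan}.

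Fix integers $Q\ge2$, $L\ge1$ and $b>Q$. An \emph{address} is a string of $2L$ digits
\[
w=(p_1,e_1,\dots,p_L,e_L)\in\{0,\dots,b-1\}^{2L}.
\]
Let $[w]$ be the integer with these digits in base $b$, with $p_1$ the most significant. Call $w$ \emph{good} if all its digits are less than $b-Q$ and some $p_i$ is divisible by $Q$. In this case, let $i(w)$ be the least such $i$. For $0\le j<Q$, let $w_j^-$ be obtained from $w$ by adding $j$ to each of $p_1,\dots,p_{i(w)}$, and let $w_j^+$ be obtained from $w_j^-$ by adding $1$ to $e_{i(w)}$. Given elements $g_0,\dots,g_{Q-1}$ of a group, with indices read modulo $Q$, put
\[
\beta(w)=g_{p_L}^{e_L}\cdots g_{p_2}^{e_2}g_{p_1}^{e_1},\qquad\alpha(w)=g_{p_L}^{e_L}\cdots g_{p_{i(w)+1}}^{e_{i(w)+1}}.
\]
The first formula applies to all addresses and the second to good ones; otherwise we set $\alpha(w)=1$.

\begin{lemma}\label{lem:code}
If $w$ is good and $0\le j<Q$, then $g_j=\alpha(w)^{-1}\beta(w_j^+)\beta(w_j^-)^{-1}\alpha(w)$.
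\end{lemma}

\begin{proof}
Put $i=i(w)$. Since $p_i+j\equiv j\pmod Q$, we have $\beta(w_j^-)=\alpha(w)g_j^{e_i}u$ and $\beta(w_j^+)=\alpha(w)g_j^{e_i+1}u$, with the same element $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:patch}]
We begin by fixing all the data which must not depend on $\zeta$. Choose a nonempty compact set $E\Subset J$ such that all the $t_m$ are supported in $E\times Y_*$, and let $(R_v)$ be a translation flow on $E$. Choose $\eta'\in(0,\eta/8]$ so small that
\begin{equation}\label{eq:flow}
T_vt_m=R_vt_mR_v^{-1}\qquad\text{for all $m$ and all }|v|\le2\eta'.
\end{equation}
We then make the following choices, in this order.
\begin{itemize}
\item Lemma~\ref{lem:sheets}, applied to $(E,\eta')$, gives $I$, $I'$ and $v_0,\dots,v_{Q-1}$.
\item Lemma~\ref{lem:sparse}, applied to $(E,\eta'/Q^2)$, gives an integer $Q_1$. Put $L=Q^{Q_1}$.
\item Lemma~\ref{lem:sparse}, applied to $(E,\eta'/(2LQ))$, gives an integer $Q_2$.
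\item Let $\eps>0$ be valid for these two applications of Lemma~\ref{lem:sparse}, and for Lemma~\ref{lem:partial} applied to each pair $(I+v_j,\eta'/(4LQ))$.
\item Choose an integer $b>\max\{QQ_2,Q/\eps\}$.
\end{itemize}
The index $c$ will range over the pairs $(j,w)$, where $0\le j<Q$ and $w$ is a good address. We put $E_c=I'+v_j$.

Now let $\zeta>0$. Let $\delta>0$ be so small that $P=b^{2L}\delta$ is less than $\zeta$, $\eps$, $\eta'$, and the distance from $I'$ to $\partial I$. For every address $w$, put
\[
A(w)=\big([w]\delta,([w]+1)\delta\big)+P\Z.
\]
These sets partition $\R$. We say that a point $x$ of the sheet $I+v_j$ has address $w$ if $x-v_j\in A(w)$. For $c=(j,w)$, put $A_c=A(w)+v_j$. The sets $F_c=A_c\cap E_c$ are pairwise disjoint.

We claim that
\begin{equation}\label{eq:bad}
\mu\Big(E\setminus\bigcup_cF_c\Big)\le3\eta'.
\end{equation}
The complement of $\bigcup_j(I'+v_j)$ in $E$ contributes at most $\eta'$. Next, fix one of the $2L$ digits, and let $B$ be the union of the sets $A(w)$ for which this digit is at least $b-Q$. Since $b>QQ_2$, the set $B$ has $Q_2$ disjoint translates. Hence $\mu((B+v_j)\cap E)\le\eta'/(2LQ)$. Summing over the digits and the sheets, these sets contribute at most $\eta'$.

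Finally, let $B_0$ be the union of the sets $A(w)$ for which all digits are less than $b-Q$ and no $p_i$ is divisible by $Q$. Enumerate as $\pi_1,\dots,\pi_L$ all the maps $\{0,\dots,Q_1-1\}\to\{0,\dots,Q-1\}$, and put
\[
q_n=\big[(\pi_1(n),0,\dots,\pi_L(n),0)\big]\,\delta,\qquad0\le n<Q_1.
\]
Adding $q_n$ to a point of $B_0$ causes no carry. So every $A(w)$ contained in $B_0+q_n$ satisfies $p_i\not\equiv\pi_i(n)\pmod Q$ for all $i$. Given $Q$ distinct values of $n$, some $\pi_i$ maps them onto $\{0,\dots,Q-1\}$, so the corresponding sets $B_0+q_n$ have no common interior point. Lemma~\ref{lem:sparse} gives $\mu((B_0+v_j)\cap E)\le Q\cdot\eta'/Q^2$. Summing over the sheets completes the proof of \eqref{eq:bad}.

We now store $t$ in two elements which repeat on all sheets. Let $\alpha(w)$ and $\beta(w)$ be the words above, evaluated at $g_i=T_{-v_i}t\in\cS$, and put
\[
U_\alpha=\Delta\Big(\prod_w\alpha(w)_{A(w)\cap I}\Big),\qquad U_\beta=\Delta\Big(\prod_w\beta(w)_{A(w)\cap I}\Big).
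\]
By Lemma~\ref{lem:sheets}(2), both have length at most $\eta'$. Over the points of the $j$-th sheet with address $w$, they agree with $\alpha_j(w)=T_{v_j}\alpha(w)$ and $\beta_j(w)=T_{v_j}\beta(w)$, respectively. Since $T_{v_j}g_j=t$, Lemma~\ref{lem:code} gives
\begin{equation}\label{eq:decode}
t=\alpha_j(w)^{-1}\beta_j(w_j^+)\beta_j(w_j^-)^{-1}\alpha_j(w)\qquad\text{for every good }w.
\end{equation}

To read $U_\beta$ at the addresses $w_j^\pm$, we use one partial translation for each sheet $j$ and each digit. Let $u\in\{\delta,b\delta,\dots,b^{2L-1}\delta\}$ be the length corresponding to one unit of the digit. The operator is $S_{A\cap(I+v_j),-nu}$, which over $A\cap(I+v_j)$ copies to $x$ what was at $x+nu$. Here $A$ is a union of sets $A(w)+v_j$, and is chosen together with $n$ as follows.
\begin{itemize}
\item For the digit $p_i$, take $n=j$, and use the addresses in which none of $p_1,\dots,p_{i-1}$ is divisible by $Q$.
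\item For the digit $e_i$, take $n=1$, and use the addresses in which $p_i$ is divisible by $Q$ but none of $p_1,\dots,p_{i-1}$ is.
\end{itemize}
In both cases, $A$ is defined by digits more significant than the one being changed. So its boundary points are at mutual distance at least $bu$, while $nu\le Qu\le\eps bu$. By Lemma~\ref{lem:partial}, each of these $2LQ$ operators increases lengths by at most $\eta'/(4LQ)$.

Let $V^+$ be obtained by applying all these operators to $U_\beta$, from the most significant digit to the least significant one. Let $V^-$ be obtained in the same way, using only the digits $p_i$. Then $\|V^\pm\|\le\frac32\eta'$, and
\[
t'=U_\alpha^{-1}V^+(V^-)^{-1}U_\alpha\qquad\text{satisfies}\qquad\|t'\|\le5\eta'.
\]

Let $c=(j,w)$. To compute $V^\pm$ over $F_c$, we trace a point $x\in F_c$ back through the operators. Its digits are then modified from the least significant to the most significant one. No carry occurs, since $w$ is good, and the point stays in its sheet, since it moves by less than $P$. Hence each set $A$ is tested on digits which have not yet been modified, and the final address is $w_j^\pm$. Put $n^\pm=[w_j^\pm]-[w]$. We conclude that $t'$ agrees over $F_c$ with
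\[
t'_c=\alpha_j(w)^{-1}\,\big(T_{-n^+\delta}\,\beta_j(w_j^+)\big)\,\big(T_{-n^-\delta}\,\beta_j(w_j^-)\big)^{-1}\alpha_j(w).
\]
Put $\tau_c=(t'_c)^{-1}t$ and $X=\prod_c(\tau_c)_{F_c}$. The element $(t')^{-1}t$ is supported over $E$, and agrees with $X$ over $\bigcup_cF_c$. By (a) and \eqref{eq:bad},
\[
\|X\|\ge\|t\|-\|t'\|-3\eta'\ge\|t\|-\eta.
\]

It remains to make the elements $\tau_c$ small. All the translations of $t$ which occur in $\tau_c$ have size at most $2\eta'$. By \eqref{eq:flow}, $\tau_c$ belongs to $\cS_J$ and is represented by a sequence
\[
\mathcal W_c(t_m,R_\delta,R_{v_0},\dots,R_{v_{Q-1}}),
\]
where the word $\mathcal W_c$ does not depend on $\delta$. The identity \eqref{eq:decode} is formal, so this word becomes trivial when its second variable is set equal to $1$. If $h=\lim\varphi(t_m)$, then
\[
\|\tau_c\|=\dist\big(\mathcal W_c(h,\varphi(R_\delta),\varphi(R_{v_0}),\dots,\varphi(R_{v_{Q-1}})),\,1\big).
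\]
By Lemma~\ref{lem:dense}, we may let $\delta\to0$ along a sequence for which $\varphi(R_\delta)\to1$. Then $\|\tau_c\|\to0$ for each of the finitely many indices $c$, so that eventually $\|\tau_c\|\le\zeta$ for all of them.
\end{proof}

\end{document}
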